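\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newenvironment{enumeratea}{\begin{enumerate}[\upshape (a)]}{\end{enumerate}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ple}{\preccurlyeq}

\begin{document}

\title[The critical window of the product rule]{Hyperscaling and the critical window of the product rule}
\author{Claude}
\date{Autonomous unpublished manuscript}
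\subjclass[2020]{Primary: 60C05, 05C80, 82B43}
\keywords{Achlioptas processes, product rule, explosive percolation, scaling window, hyperscaling, surplus}

\begin{abstract}
For every bounded-size Achlioptas rule on $n$ vertices, the critical components have size of order $n^{2/3}$ and the critical window lasts for order $n^{2/3}$ steps. We study the same question for the product rule, the standard model of explosive percolation, and determine its window up to logarithmic factors in terms of a single random size. Let $\Lambda$ be the size at birth of the first component with two independent cycles. We show that with high probability $n^{3/4+c}\le\Lambda\le n^{1-c}$, that at this moment the largest components all have size about $\Lambda$, and that the largest component keeps this order of magnitude for about $(n/\Lambda)^4$ steps. This is the hyperscaling relation $1/\nu=4d_f-3$, in a form that does not presuppose that the exponents exist. The results hold, with $4$ replaced by the number of sampled vertices, for the product rule with any number of choices, the rules of da Costa, Dorogovtsev, Goltsev and Mendes, and the triangle rule. We do not determine $d_f$ or a limit law. The main ingredients are two-sided growth estimates for a weak $\ell^p$ norm of the component sizes and a bound on the mass that is left behind at each scale.
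\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Achlioptas processes are the basic test of how far a small amount of choice can change a phase transition. One starts from the empty graph on $[n]=\{1,\dots,n\}$. At every step two uniformly random edges are offered, and a rule selects the one to be added. Write $L_i(m)$ for the size of the $i$-th largest component after $m$ steps. The \emph{surplus} of a component $\CC$ is its number of edges minus $|\CC|-1$, and $\CC$ is \emph{complex} if its surplus is at least two. Three cases show what is known.

\smallskip\noindent
(a) {\bf Erd\H{o}s--R\'enyi process:} The first edge is always used. In a window of order $n^{2/3}$ steps around $n/2$ the largest components have size of order $n^{2/3}$ and merge as a multiplicative coalescent \cite{Aldous}. The first complex component is born in this window, with a size of the same order \cite{JKLP}.

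\smallskip\noindent
(b) {\bf Bounded-size rules:} The rule does not distinguish between component sizes above a fixed bound. Spencer and Wormald \cite{SW} located the transition. Bhamidi, Budhiraja and Wang \cite{BBW} proved that the window is that of (a) up to constants, with sizes and surplus converging to the augmented multiplicative coalescent.

\smallskip\noindent
(c) {\bf Product rule:} The rule selects the edge for which the product of the two component sizes is smaller. Simulations led Achlioptas, D'Souza and Spencer \cite{ADS} to conjecture a discontinuous transition. Riordan and Warnke proved that it is continuous \cite{RWcont}, and that the process converges until the susceptibility diverges \cite{RWsub}.

\smallskip
The problem of identifying the critical window of unbounded rules such as (c) was posed in \cite{BBW}. The method used there compares the process near criticality with an Erd\H{o}s--R\'enyi process. No such comparison is available for the product rule, which joins two large components only when the rejected edge also meets large components. Nor is there a conjectured closed form for the exponents.

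In this paper we let the process mark its own window. Let $\tau$ be the step at which the first complex component appears, and let $\Lambda$ be the size of this component at step $\tau$. For the product rule our results are as follows. They hold with high probability, and ``about'' means up to a power of $\log n$.
\begin{enumeratea}
\item In Theorem \ref{thm:size} we show that $n^{3/4+c}\le \Lambda\le n^{1-c}$ for a constant $c>0$.
\item In Theorem \ref{thm:window} we describe the process below, inside and above the window. For each fixed $i$, the size $L_i(\tau)$ is about $\Lambda$. The critical components are therefore polynomially larger than for any bounded-size rule. The unit of time is $W=(n/\Lambda)^4$ steps, and the approach to the window obeys an exact power law: $\max_i i^{3/4}L_i(\tau-t)$ is about $nt^{-1/4}$ for all $W\le t\le\tau$.
\item In Corollary \ref{cor:hyper} we deduce that the number of steps during which $L_1$ is about $\Lambda$ is about $(n/\Lambda)^4$. For bounded-size rules the length of the window is instead the \emph{square} of $n$ divided by the critical size. With $r$ choices in place of two the power is $2r$, so each number of choices has its own hyperscaling relation.
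\end{enumeratea}

Section \ref{sec:defn} defines the class of rules and the functionals that we use. Section \ref{sec:results} states the results and the questions that they leave open. The proofs occupy Sections \ref{sec:approach}--\ref{sec:final}.

\section{Definitions and Notation}\label{sec:defn}

\subsection{Notation}
Throughout, $\ell\ge3$ is a fixed integer, $n$ is sufficiently large, and
\begin{equation}\label{eq:stheta}
s=\frac1{\ell-1},\qquad \theta=\frac{(\ell-2)s}{2}=\frac{1-s}{2}.
\end{equation}
The letters $c,C$ denote positive constants that depend only on $\ell$ and may change from line to line. We write $x\ple y$ if $x\le(\log n)^Cy$. An event holds \emph{with high probability} (whp) if its probability tends to one as $n\to\infty$. A \emph{dyadic} number is one of $1,2,4,\dots$. Graphs may have loops and multiple edges, and these count towards the surplus.

\subsection{Product-type rules}
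Let $\bfG(0)$ be the empty graph on $[n]$, and let $(\FF_m)$ be a filtration to which the process is adapted. At step $m+1$ we draw vertices $v_1,\dots,v_\ell$ uniformly, independently of each other and of $\FF_m$. Let $z_1,\dots,z_\ell$ be the sizes of their components in $\bfG(m)$. The rule selects two indices $i\ne j$, and $\bfG(m+1)$ is obtained by adding the edge $v_iv_j$. We say that the rule is of \emph{product type} if the selection always satisfies
\begin{equation}\label{eq:rule}
(z_iz_j)^{(\ell-2)/2}\le\prod_{k\ne i,j}z_k .
\end{equation}
In words, the geometric mean of the two selected sizes is at most that of the others. Subject to \eqref{eq:rule}, the selection may be random and may depend on the whole past. If it is a fixed function of $(z_1,\dots,z_\ell)$, we speak of a \emph{size rule}. The following rules are of product type, however ties are broken.
\begin{itemize}
\item The product rule with $r\ge2$ choices, where $\ell=2r$. Of the edges $v_1v_2,\dots,v_{2r-1}v_{2r}$ it selects one with the smallest product. The case $r=2$ is the rule of \cite{ADS}.
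\item The rules of da Costa, Dorogovtsev, Goltsev and Mendes \cite{dC1,dC2}, where $\ell=2r\ge4$. From each of two groups of $r$ vertices, a vertex in a smallest component is selected.
\item The rule that selects the two smallest of the $\ell$ sizes. For $\ell=3$ this is the triangle rule of \cite{DM}.
\end{itemize}
As in the Introduction, $\tau$ is the first step at which $\bfG(m)$ has a complex component, and $\Lambda$ is the size of that component in $\bfG(\tau)$. We set
\[
W=(n/\Lambda)^\ell .
\]

\subsection{Functionals of the component sizes}
For real $k>0$ let $N_k(m)$ be the number of vertices of $\bfG(m)$ in components of size \emph{at least} $k$. Define
\[
H(m)=\max_{k>0}k^{1/\ell}N_k(m)^{1-1/\ell},\qquad U(m)=\Bigl(\frac{H(m)}n\Bigr)^{\ell},
\]
and, with sums over the components of $\bfG(m)$,
\[
S(m)=\sum_\CC|\CC|^{1+s},\qquad M(m)=\frac{S(m)}n,\qquad Q(m)=\sum_\CC|\CC|^2 .
\]
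All of these are nondecreasing in $m$. Up to a constant factor $H$ equals $\max_i i^{1-1/\ell}L_i$, the weak norm of exponent $1+s$ of the size vector. The ratio $Q/n$ is the usual susceptibility.

We have $H(0)=n^{1-1/\ell}$ and $L_1\le H\le n$. Since $N_k(m+1)\le2N_{k/2}(m)$, we also have $H(m+1)\le2H(m)$. The definition of $H$ and the inequality $iL_i\le N_{L_i}$ give
\begin{equation}\label{eq:weak}
N_k\le H^{1+s}k^{-s}=n\,(nU/k)^s,\qquad L_i\le H\,i^{-(1-1/\ell)} .
\end{equation}
Summing the first bound over dyadic ranges of sizes, and noting that $k^sN_k\le S$, we get
\begin{equation}\label{eq:strong}
H^{1+s}\le S\le CH^{1+s}\log n,\qquad \sum_{|\CC|\le k}|\CC|^2\le CH^{1+s}k^{1-s}.
\end{equation}
In particular
\begin{equation}\label{eq:MU}
M^{\ell-1}\le CnU(\log n)^{\ell-1},\qquad M^\ell\le CUH^{1+s}(\log n)^\ell .
\end{equation}

\section{Results}\label{sec:results}

Fix a product-type rule on $\ell\ge3$ vertices. The first result bounds the critical size.

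\begin{Theorem}[{\bf Size of the critical components}]\label{thm:size}
There is $c>0$ such that whp
\[
n^{1-1/\ell+c}\le\Lambda\le n^{1-c}.
\]
\end{Theorem}

The main result describes the process around step $\tau$, with sizes measured in units of $\Lambda$ and time in units of $W$.

\begin{Theorem}[{\bf Critical scaling window}]\label{thm:window}
There are $c,C>0$ such that, with $\omega=(\log n)^C$ and $\lambda=|m-\tau|/W$, whp the following hold for all steps $m\ge0$ in the stated ranges.
\begin{enumeratea}
\item \emph{(Below the window.)} If $m\le\tau-W$, then
\[
\omega^{-1}\lambda^{-1/\ell}\Lambda\le H(m)\le\omega\lambda^{-1/\ell}\Lambda,
\qquad
\omega^{-1}\lambda^{-C}\Lambda\le L_1(m)\le\omega\lambda^{-1/\ell}\Lambda .
\]
\item \emph{(Inside the window.)} If $\tau\le m\le\tau+W/\omega$, then the total surplus of $\bfG(m)$ is at most $\omega$, and
\[
\omega^{-1}i^{-C}\Lambda\le L_i(m)\le\omega\, i^{-(1-1/\ell)}\Lambda\qquad\text{for all }1\le i\le n^c .
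\]
\item \emph{(Above the window.)} If $\tau+W\le m\le\tau+n$, then $L_1(m)\ge\omega^{-1}\lambda^{c}\Lambda$.
\end{enumeratea}
\end{Theorem}

\begin{Corollary}[{\bf Hyperscaling}]\label{cor:hyper}
Let $\Delta_A$ be the number of steps $m$ for which $(\log n)^{-A}\le L_1(m)/\Lambda\le(\log n)^A$. For every sufficiently large $A$ there is $A'$ such that whp
\[
(\log n)^{-A'}\Bigl(\frac n\Lambda\Bigr)^\ell\le\Delta_A\le(\log n)^{A'}\Bigl(\frac n\Lambda\Bigr)^\ell .
\]
In particular, suppose that $\log\Lambda/\log n\to d_f$ in probability along some sequence of $n$. Then $1-1/\ell<d_f<1$, and along that sequence $\log(\Delta_A/n)/\log n\to-1/\nu$ in probability, where
\begin{equation}\label{eq:hyper}
1/\nu=\ell\, d_f-(\ell-1).
\end{equation}
\end{Corollary}

\begin{Corollary}\label{cor:jump}
For the product rule with $r$ choices, whp the largest component gains at least $n^{1-1/(2r)+c}$ vertices in a single step.
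\end{Corollary}

To place the window we recall part of \cite[Theorem 1]{RWsub}. For every size rule there is $t_b\in(0,1]$ such that $L_1(\lfloor tn\rfloor)=O(\log n)$ whp for $t<t_b$, and $Q(\lfloor tn\rfloor)/n\to\infty$ in probability for $t\ge t_b$. The next statement confirms that $\tau$ marks the percolation transition.

\begin{Proposition}\label{prop:location}
For each $\varepsilon>0$ there is $\delta>0$ with $\liminf_n\prob\{L_1(\tau+\lceil\varepsilon n\rceil)\ge\delta n\}\ge1-\varepsilon$. If the rule is a size rule, then $\tau/n\to t_b$ in probability.
\end{Proposition}

\subsection{Background}
We comment on earlier work and on the limits of the results.
\begin{enumeratea}
\item {\bf Rigorous results:} Since \cite{BBW}, the metric structure of the critical components of bounded-size rules has been studied in \cite{BBSW}, and both sides of their window have been analyzed in \cite{RWbsr}. The latter paper singles out unbounded rules as perhaps its most important open problem. For the product rule, \cite{RWcont} gives $\max_mL_2(m)=O(n/(\log\log n)^{1/3})$ whp, and \cite{RWuniq} reduces convergence after $t_b$ to a uniqueness problem for differential equations. We know of no published theorem that gives the length of the window, or a polynomial lower bound on the critical sizes, for any of the rules in Section \ref{sec:defn}.

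\item {\bf Predictions:} For the rules of \cite{dC1,dC2}, relation \eqref{eq:hyper} is implicit in the non-rigorous scaling theory of those papers. Simulations at deterministic times show anomalous finite-size behavior \cite{Grass}. Li, Wang and Deng \cite{LWD} found that ordinary scaling reappears when time is measured from a random step, in their case the largest jump of $L_1$. Their estimates agree with \eqref{eq:hyper}:
\begin{center}
\smallskip
\begin{tabular}{lcccc}
rule & $\ell$ & $d_f$ & $1/\nu$ & $\ell d_f-(\ell-1)$\\ \hline
product rule & 4 & 0.935 & 0.740 & 0.740\\
rule of \cite{dC1} & 4 & 0.9545 & 0.8181 & 0.818\\
three candidate edges & 6 & 0.979 & 0.875 & 0.874
\end{tabular}
\smallskip
\end{center}

\item {\bf Sources of the method:} Lemma \ref{lem:keg} is \cite[Lemma 4]{RWcont} with the parameters allowed to depend on $n$. It goes back to the powder keg of Friedman and Landsberg \cite{FL}. Section \ref{sec:profile} follows the plan of \cite{RWcont}, which is to show that some vertices are left behind at many scales. In \cite{RWcont} the fraction left behind tends to zero very fast with the density of the large components. Here it is a constant, and this is what produces power laws. Locating a transition through the drift of the susceptibility is the approach of \cite{SW}. The rate at which cycles form was proposed as the natural critical quantity in \cite{dC2}.

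\item {\bf Related open questions:} Our results fall short of the distributional limit that \cite{BBW} gives for bounded-size rules. We do not prove that $d_f$ exists, and we do not remove the logarithms. Part (c) of Theorem \ref{thm:window} has no matching upper bound. In particular we do not exclude that components much larger than $\Lambda$ merge after step $\tau$, so we do not identify $\tau$ with the random step used in \cite{LWD}. The convergence of $L_1(\lfloor tn\rfloor)/n$ for $t>t_b$ is not addressed here.
\end{enumeratea}

\subsection{Organization of the paper}
In Section \ref{sec:approach} we show that before $\tau$ the norm $H$ grows on the time scale $1/U$, and that $H(\tau)$ is about $\Lambda$. This already gives the lower bound in Theorem \ref{thm:size}. In Section \ref{sec:profile} we bound $N_k(\tau)$ from below for all $k\le\Lambda$. Section \ref{sec:final} combines the two.

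\section{The approach to the critical window}\label{sec:approach}

We divide time according to the value of $H$. For $j\ge0$ let
\[
T_j=\inf\{m:H(m)\ge2^jH(0)\},\qquad U_j=2^{\ell j}/n,\qquad e_j=U_j\,(T_{j+1}\wedge\tau-T_j\wedge\tau).
\]
Step $m$ has \emph{level} $j(m)=j$ if $T_j\le m<T_{j+1}$, that is, if $U_j\le U(m)<2^\ell U_j$. Only levels $j\le\log_2n$ occur. The variable $e_j$ is the time spent at level $j$ before $\tau$, in its natural unit. We also use the stopping time
\[
\tau'=\tau+\bigl\lfloor U(\tau)^{-1}(\log n)^{-3\ell}\bigr\rfloor .
\]
The aim of this section is the following result.

\begin{Proposition}\label{prop:good}
There is $c_1>0$ such that whp all of the following hold.
\begin{enumeratea}
\item $\sum_{j=i}^{i'}e_j\le C(i'-i+\log\log n)$ for all $i\le i'$.
\item For all $m<\tau$,
\[
(\tau-m)U(m)\le C\log\log n,\qquad \sum_{m'=m}^{\tau-1}U(m')\le C\log\frac{H(\tau)}{H(m)}+C\log\log n .
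\]
\item For all $m<m'$ with $H(m')\ge H(m)\log n$, we have $(m'-m)U(m)\ge(\log n)^{-\ell-2}$.
\item $Q(\tau)\ple Q(m)\,(H(\tau)/H(m))^C$ for all $m\le\tau$.
\item The total surplus of $\bfG(\tau')$ is at most $(\log n)^{\ell+1}$, and $\Lambda\le H(\tau)\ple\Lambda$.
\item $\Lambda\ge n^{1-1/\ell+c_1}$.
\end{enumeratea}
\end{Proposition}

\subsection{Drift estimates}
Given $\bfG(m)$, let $X,Y,Z_1,\dots,Z_{\ell-2}$ be the component sizes of independent uniform vertices. We write $\av{\cdot}_m$ for the expectation over these vertices, so that $\av{X^s}_m=M(m)$. Let $w_m(p)$ be the probability that $Z_1\cdots Z_{\ell-2}\ge p^{(\ell-2)/2}$. By \eqref{eq:rule} and a union bound over the pair of selected indices, any two components $\CC,\CC'$ of $\bfG(m)$, equal or not, satisfy
\begin{equation}\label{eq:pair}
\prob\{\text{step $m+1$ joins $\CC$ to $\CC'$}\mid\FF_m\}\le\ell^2\,\frac{|\CC||\CC'|}{n^2}\,w_m(|\CC||\CC'|).
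\end{equation}
This is the only way in which \eqref{eq:rule} is used. Markov's inequality gives $w_m(p)\le\av{X^t}_m^{\ell-2}p^{-t(\ell-2)/2}$ for every $t>0$. For $t=s$ this reads
\begin{equation}\label{eq:w}
w_m(p)\le M(m)^{\ell-2}p^{-\theta}.
\end{equation}

\begin{Lemma}\label{lem:drift}
For every $m$,
\[
\E[S(m+1)-S(m)\mid\FF_m]\le CM(m)^\ell,\qquad \E[Q(m+1)-Q(m)\mid\FF_m]\le CU(m)Q(m).
\]
\end{Lemma}

\begin{proof}
Merging components of sizes $x\ge y$ increases $S$ by at most $4x^sy$. Since $1-\theta=s+\theta$, we have $x^sy(xy)^{-\theta}=x^sy^s(y/x)^\theta\le x^sy^s$. The first bound now follows from \eqref{eq:pair} and \eqref{eq:w}.

The same merger increases $Q$ by $2xy$. Taking $t=2/\ell$ in the bound on $w_m$ shows that the drift of $Q$ is at most $C\av{X^{2/\ell}}_m^\ell$. Put $\chi=\av{X}_m=Q/n$. Since $s<2/\ell<1$, the bound \eqref{eq:weak} gives, for any $K>0$,
\[
\av{X^{2/\ell}}_m\le\av{(X\wedge K)^{2/\ell}}_m+\chi K^{2/\ell-1}\le C(nU)^sK^{2/\ell-s}+\chi K^{2/\ell-1}.
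\]
With $K^{1-s}=\chi(nU)^{-s}$, the right side is at most $C(nU\chi)^{1/\ell}=C(UQ)^{1/\ell}$.
\end{proof}

It follows from the second bound that
\begin{equation}\label{eq:super}
Q(m)\exp\Bigl(-C\sum_{m'<m}U(m')\Bigr)\quad\text{is a nonnegative supermartingale.}
\end{equation}

\subsection{The time spent at one level}
The two lemmas below hold for any rule that adds an edge between two of the $\ell$ sampled vertices. In both, $m$ may be a finite stopping time.

\begin{Lemma}[{cf.\ \cite[Lemma 4]{RWcont}}]\label{lem:keg}
Let $k$ be $\FF_m$-measurable with $N=N_k(m)>0$, and let $t=\lceil4n^\ell/(kN^{\ell-1})\rceil$. Then $t\le5n^\ell/(kN^{\ell-1})$ and
\[
\prob\{L_1(m+t)<N/\ell^2\mid\FF_m\}\le e^{-N/(4k)}.
\]
\end{Lemma}

\begin{proof}
The bound on $t$ holds because $k\le N\le n$. Let $V$ be the set of the $N$ vertices counted by $N_k(m)$. While $L_1<N/\ell^2$, the sampled vertices lie in $V$ and in $\ell$ distinct components with probability at least $\frac12(N/n)^\ell$. Each such step reduces the number of components that meet $V$, so there are fewer than $N/k$ such steps. The probability in question is therefore at most the probability that a binomial variable with mean at least $2N/k$ is less than $N/k$. Chernoff's bound completes the proof.
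\end{proof}

\begin{Lemma}\label{lem:level}
Given $\FF_m$, with probability at least $c$, within $\lceil4/U(m)\rceil$ further steps either $H$ reaches $2H(m)$ or the graph has a complex component.
\end{Lemma}

\begin{proof}
Let $k$ attain the maximum that defines $H=H(m)$, and let $N=N_k(m)$. Then $kN^{\ell-1}=H^\ell$. If $N\ge2\ell^2H$, apply Lemma \ref{lem:keg}, and recall that the norm is always at least the largest size. Otherwise $k\ge(2\ell^2)^{1-\ell}H$, so some component has at least $cH$ vertices. At each later step all $\ell$ sampled vertices lie in this vertex set with probability at least $cU(m)$, and then the surplus of its component increases. This happens twice in $\lceil4/U(m)\rceil$ steps with probability at least $c$.
\end{proof}

Applying Lemma \ref{lem:level} to successive blocks of steps shows that $\tau<\infty$ almost surely and that $e_j$ has an exponential tail, uniformly in $j$ and in the past. Thus there is $\gamma=\gamma(\ell)>0$ with
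\begin{equation}\label{eq:ej}
\E[\exp(\gamma e_j)\mid\FF_{T_j\wedge\tau}]\le2\qquad\text{for all }j .
\end{equation}

\subsection{Proof of Proposition \ref{prop:good}}
(a) By \eqref{eq:ej}, $\E\exp(\gamma\sum_{j=i}^{i'}e_j)\le2^{i'-i+1}$. So for suitable $C$ the bound fails for a given pair $(i,i')$ with probability at most $(\log n)^{-3}$. Only $O((\log n)^2)$ pairs matter.

(b) We have $\tau-m\le\sum_{j\ge j(m)}e_j/U_j$ and $\sum_{m'=m}^{\tau-1}U(m')\le2^\ell\sum_{j=j(m)}^{j(\tau)}e_j$. Both claims follow from (a). We note the special case
\begin{equation}\label{eq:sumU}
\sum_{m<\tau}U(m)\le C\log n .
\end{equation}

(c) For $j\ge1$ let $T_j'$ be the first step with $S\ge2^jn$. One step multiplies $S$ by at most $2^s\le\sqrt2$. Hence $S$ must increase by at least $2^{j-1}n$ between $T_j'$ and $T_{j+1}'$, while its drift there is at most $C2^{j\ell}$ by Lemma \ref{lem:drift}. By Markov's inequality,
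\[
\prob\{T_j'<\infty,\ T_{j+1}'-T_j'\le t\}\le Ct\,2^{j(\ell-1)}/n .
\]
Since $S\le n^2$, a union bound shows that whp $T_{j+1}'-T_j'\ge n2^{-j(\ell-1)}(\log n)^{-2}$ whenever $T_j'<\infty$. Now suppose that $H(m')\ge H(m)\log n$. Then $S(m')\ge4S(m)$ by \eqref{eq:strong}. Choose $j$ with $M(m)<2^j\le2M(m)$. Then $m<T_j'$ and $T_{j+1}'\le m'$. Therefore $m'-m\ge cnM(m)^{1-\ell}(\log n)^{-2}$, and \eqref{eq:MU} gives (c).

(d) Apply Markov's inequality to \eqref{eq:super} between the times $T_j\wedge\tau$ and $\tau$. Whp, for all $j\le\log_2n$,
\[
Q(\tau)\le(\log n)^2\,Q(T_j\wedge\tau)\exp\Bigl(C\sum_{T_j\le m'<\tau}U(m')\Bigr).
\]
Take $j=j(m)$. Then $Q(T_j)\le Q(m)$ and $H(T_j)\ge H(m)/2$, so (d) follows from (b).

(e) We use the following standard bound. If $A_{m+1}\in\FF_{m+1}$ has conditional probability $p_m$ given $\FF_m$, then for any stopping time $T$ and any $y,y'>0$,
\begin{equation}\label{eq:lenglart}
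\prob\Bigl\{\sum_{m<T}\ind_{A_{m+1}}\ge y,\ \sum_{m<T}p_m\le y'\Bigr\}\le y'/y .
\end{equation}
To see this, stop just before the sum of the $p_m$ exceeds $y'$ and apply Markov's inequality.

The total surplus is the number of steps so far whose edge fell inside a component. Since $2-2\theta=1+s$, the bounds \eqref{eq:pair}, \eqref{eq:w} and \eqref{eq:MU} show that such a step has conditional probability at most
\[
CM^{\ell-2}S/n^2=CM^{\ell-1}/n\le CU(\log n)^{\ell-1}.
\]
By (c) we have $U(m)\le U(\tau)(\log n)^\ell$ for $m\le\tau'$, so \eqref{eq:sumU} also holds with $\tau'$ in place of $\tau$. Now \eqref{eq:lenglart} with $y=(\log n)^{\ell+1}$ and $y'=C(\log n)^\ell$ proves the first claim.

For the second claim, let $\delta=(\log n)^{-3\ell-3}$ and $A_{m+1}=\{\tau=m+1,\ \Lambda\le\delta H(m)\}$. On $A_{m+1}$ the new edge joins two components of surplus one, possibly equal, each of size at most $\delta H(m)$. If $\bfG(m)$ has $J$ components of surplus one, then
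\[
p_m\le CJ^2(\delta H)^{1+s}M^{\ell-2}/n^2\le CJ^2\delta\,U(\log n)^{\ell-1}.
\]
By the first claim and \eqref{eq:sumU}, whp $\sum_{m<\tau}p_m\le C/\log n$. So \eqref{eq:lenglart} with $y=1$ shows that whp $\Lambda>\delta H(\tau-1)\ge\delta H(\tau)/2$.

(f) By (e), $n^{2/3}\le H(0)\le H(\tau)\ple\Lambda$. By (d) with $m=0$,
\[
n^{4/3}\ple\Lambda^2\le Q(\tau)\ple n\,(H(\tau)/H(0))^C .
\]
Hence $H(\tau)\ge n^cH(0)$, and another application of (e) gives (f). \qed

\section{Component sizes at time $\tau$}\label{sec:profile}

In this section we prove that the number of vertices in components of size at least $k$ grows polynomially as $k$ decreases from $\Lambda$.

\begin{Theorem}\label{thm:profile}
There is $c>0$ such that whp $\Lambda(\Lambda/k)^c\ple N_k(\tau)$ for all $1\le k\le\Lambda$.
\end{Theorem}

The scales at which we argue will be chosen by looking at $\bfG(\tau)$, so they depend on the future of the process. For this reason the proof is pathwise. Apart from Proposition \ref{prop:good}, its only probabilistic input is the following bound, which is uniform over time intervals.

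\begin{Lemma}\label{lem:conc}
Let $\xi_m\in[0,1]$ be $\FF_{m+1}$-measurable. With probability at least $1-1/n$,
\[
\sum_{m'\le m<m''}\xi_m\le2\sum_{m'\le m<m''}\E[\xi_m\mid\FF_m]+(\log n)^2\qquad\text{for all }m'\le m''\le n^2 .
\]
\end{Lemma}

\begin{proof}
Since $e^\xi\le1+2\xi$ on $[0,1]$, the variable $\exp(\xi_m-2\E[\xi_m\mid\FF_m])$ has conditional mean at most one. So each inequality fails with probability at most $e^{-(\log n)^2}$.
\end{proof}

\subsection{Regular scales}\label{sec:regular}
We work on the event of Proposition \ref{prop:good}. There $\tau\le Cn\log\log n\le n^2$. In this section $N_k$ without an argument means $N_k(\tau)$, and $h=H(\tau)$. Up to step $\tau$ no component is larger than $h$. Set
\[
\eta=s/4,\qquad\kappa=\min\{s/8,\,c_1/2\},\qquad c_2=\kappa\eta/8 .
\]
Let $k_0$ be a dyadic number such that $\rho=k_0/h$ is at most $(\log n)^{-B}$, and put $q=\log_2(1/\rho)$. Since $h\ple\Lambda$, we can fix the constant $B\ge1$ so that
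\begin{equation}\label{eq:B}
(\log n)^{\ell+3}\,h/\Lambda\le\rho^{-c_2}.
\end{equation}
Our goal is the inequality $N_{k_0}\ge\Lambda\rho^{-c}$. We may therefore assume that
\begin{equation}\label{eq:assume}
N_{k_0}\le h\rho^{-c_2}.
\end{equation}

Let $\XX$ be the set of dyadic $x$ with $h\rho^{2\kappa}\le x\le h\rho^\kappa$. For $x\in\XX$, \eqref{eq:B} gives $x(\log n)^3\le\Lambda\le N_x$. The natural unit of time at scale $x$ is
\[
D_x=\frac{n^\ell}{xN_x^{\ell-1}} .
\]
It satisfies
\begin{equation}\label{eq:D}
n/x\le D_x\le n,\qquad\rho^{-\kappa/2}\le U(\tau)D_x\le\rho^{-1}.
\end{equation}
Indeed, $D_x\le n$ because $xN_x^{\ell-1}\ge n^{-2\kappa}\Lambda^\ell\ge n^{\ell-1}$ by Proposition \ref{prop:good}(f). The bounds on $U(\tau)D_x=(h/x)(h/N_x)^{\ell-1}$ follow from \eqref{eq:B}, \eqref{eq:assume} and $c_2(\ell-1)=\kappa/32$.

Given a constant $R_0\ge2$, let $j_x$ be the integer with $R_0\le U_{j_x}D_x<2^\ell R_0$. By \eqref{eq:D}, for large $n$,
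\begin{equation}\label{eq:jx}
j_x\ge1,\qquad j(\tau)-q\le j_x\le j(\tau).
\end{equation}
Call a dyadic $x\ge k_0$ \emph{regular} if
\[
N_k\le N_x(x/k)^\eta\qquad\text{for all dyadic }k\in[k_0,x].
\]
Finally put $\bar e_j=\sum_{i\ge j}2^{j-i}e_i$. The next lemma says that a fixed fraction of the mass is left behind near every regular scale, provided that the process did not linger at the corresponding level or just above it.

\begin{Lemma}\label{lem:behind}
For every $A\ge1$ there are constants $R_0,b\ge2$ and $\delta>0$ such that whp the following holds. For every $k_0$ as above that satisfies \eqref{eq:assume}, and every regular $x\in\XX$ with $\bar e_{j_x}\le A$,
\[
N_{x/b}\ge(1+\delta)N_{2bx}.
\]
\end{Lemma}

We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem \ref{thm:profile}]
We count the scales to which Lemma \ref{lem:behind} applies. Consider $f(x)=\log_2(N_xx^\eta)$ on the dyadic numbers in $[k_0,h\rho^\kappa]$. The regular scales are those at which $f$ equals its running maximum. Doubling $x$ increases $f$ by at most $\eta$, so the running maximum increases only at regular scales, and by at most $\eta$ at each. Over the whole range, $\log_2N_x$ decreases by at most $\log_2(N_{k_0}/\Lambda)\le2c_2q$. Hence at most $2c_2q/\eta=\kappa q/4$ scales are not regular. As $|\XX|\ge\kappa q-1$, at least $\kappa q/2$ elements of $\XX$ are regular.

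If $x<x'$ are regular, then $D_x/D_{x'}\ge(x'/x)^{1-\eta(\ell-1)}=(x'/x)^{3/4}$. So at most $2\ell$ regular scales share a value of $j_x$. By Proposition \ref{prop:good}(a), the sum of $\bar e_j$ over the levels allowed by \eqref{eq:jx} is at most $Cq$. Thus at most $2\ell Cq/A$ regular $x\in\XX$ have $\bar e_{j_x}>A$, whatever the value of $R_0$. Fix $A$ so that this is at most $\kappa q/4$.

Lemma \ref{lem:behind} now applies to at least $\kappa q/4$ scales. Among them we can choose at least $cq$ for which the intervals $[x/b,2bx)$ are disjoint. These intervals lie in $[k_0,\Lambda]$. Therefore $N_{k_0}\ge(1+\delta)^{cq}\Lambda$, which is the required bound $N_{k_0}\ge\Lambda\rho^{-c}$ with a new $c$.

If $1\le k\le\frac12h(\log n)^{-B}$, apply this bound to the dyadic $k_0\in[k,2k)$. For larger $k\le\Lambda$ the theorem follows from $N_k\ge\Lambda$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:behind}}
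Fix $k_0$ and $x$ as in the statement, and write
\[
a=N_x/n,\qquad D=D_x=\frac{n}{xa^{\ell-1}},\qquad R(m)=U(m)D,\qquad m_0=T_{j_x}.
\]
By \eqref{eq:jx} we have $m_0\le\tau$. Also $R_0\le R(m_0)\le4^\ell R_0$. We will choose $R_0$, then $b$, and then a further constant $K$. Constants $C$ do not depend on these three or on $A$, and all $o(\cdot)$ terms are uniform in $k_0$ and $x$. Lemma \ref{lem:conc} will be applied to two sequences for each dyadic $x\le n$. Their definitions involve only $x$, $b$ and $K$, so whp its conclusion holds for all of them.

The plan is to show that at step $m_0$ a fixed fraction of $N_x$ vertices lies in components of size comparable to $x$, and that a fixed fraction of these components still has such a size at step $\tau$.

\smallskip\noindent
{\bf Step 1: Merging rates near scale $x$.} Let $m_0\le m\le\tau$ and $R=R(m)\ge1$. Monotonicity in $m$, regularity of $x$ and \eqref{eq:weak} give, for dyadic $k$,
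\begin{equation}\label{eq:tail}
\frac{N_k(m)}n\le
\begin{cases}
a(x/k)^{\eta}, & k_0\le k\le x,\\
a\min\{1,(Rx/k)^s\}, & k\ge x.
\end{cases}
\end{equation}
For $K\ge1$ let $\phi_K(v)=\min\{Kv/x,1\}$. We have $\eta<s/2<s$ and $\eta+\theta/2=1/4$. Summing \eqref{eq:tail} over dyadic ranges therefore gives
\begin{equation}\label{eq:moments}
\av{(X/x)^{s/2}\ind_{X\ge k_0}}_m\le CaR^{s/2},\qquad
\av{\phi_K(X)(x/X)^{\theta/2}\ind_{X\ge k_0}}_m\le CaK^{1/4}.
\end{equation}

Put $p_0=h^2\rho^{1/(\ell-2)}$, and recall that all sizes are at most $h$. If two sizes satisfy $uv\ge p_0$, then $u,v\ge k_0$. Moreover, the inequality $Z_1\cdots Z_{\ell-2}\ge(uv)^{(\ell-2)/2}$ then forces $Z_i\ge h\rho^{1/2}\ge k_0$ for every $i$. Markov's inequality and the first bound in \eqref{eq:moments} yield
\begin{equation}\label{eq:wlocal}
w_m(uv)\le Ca^{\ell-2}R^\theta(x/u)^{\theta/2}(x/v)^{\theta/2}\qquad\text{if }uv\ge p_0 .
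\end{equation}
Pairs with a smaller product are negligible. By \eqref{eq:w}, $\av{XYw_m(XY)\ind_{XY<p_0}}_m\le M(m)^\ell p_0^\theta$. So \eqref{eq:MU} and \eqref{eq:sumU} give
\begin{equation}\label{eq:error}
\sum_{m<\tau}\av{XYw_m(XY)\ind_{XY<p_0}}_m\le Ch^2\rho^{s/2}(\log n)^{\ell+1}=o(xN_x).
\end{equation}
The last step uses $xN_x\ge h\rho^{s/4}\Lambda$ and \eqref{eq:B}.

The factor $R(m)^\theta$ in \eqref{eq:wlocal} becomes very large as $m$ approaches $\tau$, but its sum stays small. Splitting the steps by level and using $\theta<1/2$ and $\ell(1-\theta)\ge1$, we get
\begin{equation}\label{eq:I}
I:=\frac1D\sum_{m_0\le m<\tau}R(m)^\theta\le C\sum_{j\ge j_x}e_j(U_jD)^{\theta-1}\le CR_0^{-1/2}\bar e_{j_x}\le CAR_0^{-1/2}.
\end{equation}

\smallskip\noindent
{\bf Step 2: The mass is near scale $x$ at step $m_0$.} Let $\Phi(m)=\sum_\CC|\CC|\phi_1(|\CC|)$, so that $\Phi(\tau)\ge N_x$. Merging sizes $u$ and $v$ increases $\Phi$ by
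\[
u\bigl(\phi_1(u+v)-\phi_1(u)\bigr)+v\bigl(\phi_1(u+v)-\phi_1(v)\bigr)\le2x\phi_1(u)\phi_1(v)\le\min\{2x,\,2uv/x\}.
\]
By \eqref{eq:pair}, \eqref{eq:wlocal} and \eqref{eq:moments}, pairs with $uv\ge p_0$ contribute at most $Cxa^\ell R(m)^\theta=CN_xR(m)^\theta/D$ to the drift of $\Phi$ at step $m$. By \eqref{eq:error}, the other pairs contribute $o(N_x)$ in total. Lemma \ref{lem:conc}, applied to the increments of $\Phi/(2x)$, gives
\[
\Phi(\tau)-\Phi(m_0)\le CIN_x+o(N_x)+2x(\log n)^2=(CI+o(1))N_x .
\]
Using \eqref{eq:I}, fix $R_0$ so large that $I\le1$ and $\Phi(m_0)\ge N_x/2$.

Let $b$ be dyadic, and consider the contributions to $\Phi(m_0)$. Components of size less than $k_0$ contribute at most $Ch^2\rho^{1-s}/x=o(N_x)$, by \eqref{eq:strong}. By \eqref{eq:tail}, those with size in $[k_0,x/b)$ contribute at most $Cb^{\eta-1}N_x$, and those of size at least $bx$ contribute at most $(4^\ell R_0/b)^sN_x$. Fix $b$ so that the total of the three is at most $N_x/4$ for large $n$. Then
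\begin{equation}\label{eq:many}
\text{$\bfG(m_0)$ has at least $N_x/(4bx)$ components with size in $[x/b,bx)$.}
\end{equation}

\smallskip\noindent
{\bf Step 3: Some of it stays there.} For $K\ge b$ define
\[
g(u)=\bigl(e^{-Ku/x}-e^{-2Kb}\bigr)^+\ind_{u\ge x/b},\qquad\hat g(u)=e^{-Ku/x}\ind_{x/b\le u<2bx},
\]
and let $V(m)=\sum_\CC g(|\CC|)$. By \eqref{eq:tail}, for $m\le\tau$ at most $b^2N_x/x$ components have size at least $x/b$. Hence
\begin{equation}\label{eq:Vhat}
\sum_\CC\hat g(|\CC|)\le\hat V(m):=V(m)+e^{-2Kb}b^2N_x/x .
\end{equation}
Merging sizes $u\ge v$ decreases $V$ by
\[
g(u)-g(u+v)+g(v)\le\hat g(u)\phi_K(v)+\hat g(v)\phi_K(u)\le\min\{2,\,2Kb\,uv/x^2\}.
\]
Here we used that $g(v)>0$ implies $u\ge x/b$, and so $\phi_K(u)=1$.

By \eqref{eq:Vhat}, $\av{\hat g(X)(x/X)^{\theta/2}}_m\le2bx\hat V(m)/n$. Combine this with \eqref{eq:pair}, \eqref{eq:wlocal} and \eqref{eq:moments}. Pairs with $uv\ge p_0$ contribute at most $CbK^{1/4}R(m)^\theta\hat V(m)/D$ to the conditional mean of $(V(m)-V(m+1))^+$. By \eqref{eq:error}, the other pairs contribute $o(N_x/x)$ in total. Apply Lemma \ref{lem:conc} to $\frac12(V(m)-V(m+1))^+$, and recall that $N_x/x\ge(\log n)^3$. For $m_0\le m'\le m''\le\tau$ we obtain
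\begin{equation}\label{eq:gronwall}
\hat V(m'')\ge\hat V(m')-\sum_{m'\le m<m''}r_m\hat V(m)-o(N_x/x),\qquad r_m=CbK^{1/4}R(m)^\theta/D .
\end{equation}

The sum of the $r_m$ is at most $CbK^{1/4}$, because $I\le1$. Each $r_m$ is $o(1)$, because $R(m)\le D$ and $D\ge n/x\to\infty$. We can therefore cut $[m_0,\tau]$ into at most $CbK^{1/4}$ consecutive intervals, on each of which the $r_m$ sum to at most $1/2$. On one such interval, apply \eqref{eq:gronwall} from a step at which $\hat V$ is largest to the right endpoint. This shows that the final value of $\hat V$ is at least half its initial value, up to an error $o(N_x/x)$. By \eqref{eq:many} and \eqref{eq:Vhat}, $\hat V(m_0)\ge e^{-Kb}N_x/(4bx)$. Consequently
\[
V(\tau)\ge\Bigl(\frac{2^{-CbK^{1/4}}e^{-Kb}}{4b}-b^2e^{-2Kb}-o(1)\Bigr)\frac{N_x}x .
\]
Fix $K$ so large that the first term in the bracket exceeds the second. Then $V(\tau)\ge\delta bN_x/x$ for a constant $\delta>0$. Since $g\le1$ and $g$ vanishes outside $[x/b,2bx)$,
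\[
N_{x/b}-N_{2bx}\ge(x/b)V(\tau)\ge\delta N_x\ge\delta N_{2bx}.
\]
This proves the lemma. \qed

\section{Proofs of the main results}\label{sec:final}

In the first three subsections we work on the events of Proposition \ref{prop:good} and Theorem \ref{thm:profile}.

\subsection{Proof of Theorem \ref{thm:size}}
The lower bound is Proposition \ref{prop:good}(f). Theorem \ref{thm:profile} with $k=1$ gives $\Lambda^{1+c}\ple n$, which implies the upper bound. \qed

\subsection{Proof of Theorem \ref{thm:window}}
(a) We have $(\tau-m)U(m)=\lambda(H(m)/\Lambda)^\ell$. Proposition \ref{prop:good}(b) therefore gives $L_1(m)\le H(m)\ple\lambda^{-1/\ell}\Lambda$. If $H(\tau)\ge H(m)\log n$, then Proposition \ref{prop:good}(c) gives $\lambda^{-1/\ell}\Lambda\ple H(m)$. Otherwise $H(m)\ge\Lambda/\log n$, and the same bound holds because $\lambda\ge1$. In particular $H(\tau)/H(m)\ple\lambda^{1/\ell}$. By Proposition \ref{prop:good}(d) and \eqref{eq:strong},
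\[
\Lambda^2\le Q(\tau)\ple\lambda^CQ(m)\ple\lambda^C\Lambda^{1+s}L_1(m)^{1-s}.
\]
This is the lower bound on $L_1(m)$.

(b) Since $H(\tau)\ple\Lambda$, we have $m\le\tau'$ if the exponent in $\omega$ is large enough. The bound on the surplus is then Proposition \ref{prop:good}(e). By Proposition \ref{prop:good}(c), $H(m)\le H(\tau)\log n\ple\Lambda$, and \eqref{eq:weak} gives the upper bound on $L_i(m)$. For $1\le k\le\Lambda$, Theorem \ref{thm:profile} shows that the number of components of $\bfG(m)$ of size at least $k$ is at least
\[
N_k(\tau)/L_1(m)\ge(\log n)^{-C}(\Lambda/k)^c .
\]
Choose $k$ so that the right side equals $i$. Since $\Lambda\ge n^{2/3}$, this $k$ is at least $1$ when $i$ is at most a small power of $n$. Then $L_i(m)\ge k$, which is the lower bound.

(c) Apply Lemma \ref{lem:keg} at step $\tau$ to every dyadic $k\le\Lambda(\log n)^{-2}$. Since $N_k(\tau)\ge\Lambda$, whp for all these $k$ the largest component reaches size $N_k(\tau)/\ell^2$ within $5W\Lambda/k$ steps after $\tau$. If $\lambda\le10(\log n)^2$, the claim follows from $L_1(m)\ge\Lambda$. Otherwise note that $\lambda\le n/W\le\Lambda$, and take the dyadic $k\in[5\Lambda/\lambda,10\Lambda/\lambda)$. Then $L_1(m)\ge N_k(\tau)/\ell^2$, and Theorem \ref{thm:profile} completes the proof. \qed

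\subsection{Proofs of the corollaries}
For large $A$, Theorem \ref{thm:window}(b) gives $\Delta_A\ge W/\omega$. By parts (a) and (c), the monotonicity of $L_1$ and the bound $n/W\ge n^c$, every step counted by $\Delta_A$ has $\lambda$ at most a power of $\log n$. This proves the bounds on $\Delta_A$. The statement about exponents follows on taking logarithms and using Theorem \ref{thm:size}. This proves Corollary \ref{cor:hyper}.

By Theorems \ref{thm:size} and \ref{thm:window}(b), whp $L_2(\tau)\ge y:=n^{1-1/\ell+c}$ for a suitable $c>0$. Under the product rule the graph almost surely becomes connected, since at every step all the offered edges join two given components with positive probability. So there is a last step $m$ with $L_2(m)\ge y$. Step $m+1$ must join the two largest components, and it increases $L_1$ by at least $y$. This proves Corollary \ref{cor:jump}. \qed

\subsection{Proof of Proposition \ref{prop:location}}
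Fix $j$. By Theorem \ref{thm:size}, whp $T_j\le\tau$. By \eqref{eq:ej}, the sum $\sum_{m<T_j\wedge\tau}U(m)\le2^\ell\sum_{i<j}e_i$ is tight. By \eqref{eq:super}, so is $Q(T_j\wedge\tau)/n$.

Take $j$ with $5\cdot2^{-\ell j}\le\varepsilon$, and take $K$ such that $Q(T_j\wedge\tau)\le Kn$ with probability at least $1-\varepsilon$. Suppose that this holds and that $T_j\le\tau$. Let $k$ attain the maximum in $H(T_j)$, and let $N=N_k(T_j)$. Then $kN^{\ell-1}\ge2^{\ell j}n^{\ell-1}$ and $kN\le Kn$. Hence $N\ge K^{-1/(\ell-2)}n$, and $k$ is bounded. By Lemma \ref{lem:keg}, whp the largest component has size at least $N/\ell^2$ within $\varepsilon n$ steps after $T_j$. This proves the first claim.

Now consider a size rule. For $t<t_b$ we have $\tau>tn$ whp, because $\Lambda\ge n^{2/3}$. In the other direction, $Q(\lfloor t_bn\rfloor)/n\to\infty$ in probability while $Q(T_j\wedge\tau)/n$ is tight. So for each fixed $j$, whp $T_j\wedge\tau\le t_bn$. By \eqref{eq:ej},
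\[
\E[\tau-T_j\wedge\tau]=\sum_{i\ge j}\E[e_i]/U_i\le C2^{-\ell j}n .
\]
Therefore $\limsup_n\prob\{\tau\ge(t_b+\varepsilon)n\}\le C2^{-\ell j}/\varepsilon$. Letting $j\to\infty$ completes the proof. \qed

\end{document}
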